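# The Hermitian Campana–Peternell conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Fano manifold carrying a Hermitian metric of Griffiths semipositive curvature is rational homogeneous. This is Ustinovskiy's Hermitian version of the Campana–Peternell conjecture. It suffices to assume that the manifold is rationally connected and that the orthogonal bisectional curvature is nonnegative. If the manifold has no projective space as a factor, the dual metric is a constant Hermitian combination of global holomorphic vector fields. We deduce a classification of the compact Kähler manifolds that admit a Griffiths semipositive Hermitian metric.

## 1. Introduction

Manifolds are connected, metrics are smooth, and varieties are complex. Let $R$ be the curvature of the Chern connection $\nabla$ of a Hermitian metric $g$ on $X$. We consider two conditions on vectors of type $(1,0)$.

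- **(G)** *Griffiths semipositivity*, or nonnegative bisectional curvature: $R(v,\bar v,w,\bar w)\ge0$ for all $v,w$.
- **(O)** *Nonnegative orthogonal bisectional curvature*: $R(v,\bar v,w,\bar w)\ge0$ whenever $v\perp w$.

### Previous results

Mori [Mori] and Siu–Yau [SY] characterized projective space by positivity of the tangent bundle. Mok [Mo1] classified compact manifolds with a *Kähler* metric satisfying (G), and Gu–Zhang [GZ] extended this to (O). The Fano manifolds that occur are the Hermitian symmetric spaces.

Every rational homogeneous manifold $G/P$ has a globally generated tangent bundle, and hence a *Hermitian* metric satisfying (G). Ustinovskiy conjectured the converse: a compact Hermitian manifold satisfying (G), with positive Chern–Ricci form, is rational homogeneous ([U1], [U3, Conjecture 1.3]). With this aim he constructed a Hermitian curvature flow that preserves (G) and (O) [U1, U2]. As he notes in [U3], even the existence of one nonzero holomorphic vector field was unknown.

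Campana and Peternell [CP] conjectured the same conclusion for Fano manifolds with nef tangent bundle. The known cases of their conjecture give cases of Ustinovskiy's. They include:

- dimension at most five, completed by Kanemitsu [Ka1] after work of Campana, Peternell, Mok, Hwang and Watanabe;
- dimension six, in a recent preprint [OA];
- Picard number greater than $\dim X-5$ [Ka2];
- manifolds whose elementary contractions are all smooth $\mathbb P^1$-fibrations [OSWW].

### New results

We prove Ustinovskiy's conjecture in all dimensions, under weaker hypotheses.

**Theorem A.** *Let $X$ be a rationally connected projective manifold, for example a Fano manifold. The following are equivalent.*

1. *$X$ is rational homogeneous.*
2. *$X$ has a Hermitian metric satisfying* (G).
3. *$X$ has a Hermitian metric satisfying* (O).

Say that $X$ *has a projective factor* if $X\cong X'\times\mathbb P^a$ with $a\ge1$, where $X'$ may be a point.

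**Theorem B.** *Let $X$ be a rationally connected projective manifold with no projective factor, and let $g$ satisfy* (O). *Then there are $V_1,\dots,V_N\in H^0(X,T_X)$ and a constant Hermitian matrix $(a_{\alpha\beta})$ such that*
$$g^{i\bar j}=\sum_{\alpha,\beta}a_{\alpha\beta}\,V_\alpha^i\,\overline{V_\beta^j}.$$

Projective factors must be excluded, since every $C^2$-small perturbation of the Fubini–Study metric satisfies (G).

The first corollary has no Kähler or algebraicity assumption.

**Corollary C.** *Let $X$ be a compact complex manifold with a Hermitian metric satisfying* (G). *Suppose that the Chern–Ricci form is positive at one point, or that some Chern number of $X$, such as the Euler characteristic, is nonzero. Then $X$ is rational homogeneous.*

**Corollary D.** *A compact Kähler manifold $X$ admits a Hermitian metric satisfying* (G) *if and only if*
$$X\cong(\mathbb C^q\times F)/\Gamma,$$
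*where $F$ is rational homogeneous or a point, and $\Gamma$ is a discrete subgroup of $(\mathbb C^q\rtimes U(q))\times G_c$ acting freely, for some compact subgroup $G_c\subset\operatorname{Aut}(F)$.*

We do not prove the conjecture for nef tangent bundles. It does not follow formally from Theorem A, since even an ample bundle need not have a Griffiths semipositive metric [DX].

### Method

The proof uses no flow. Condition (O) forces the dual metric to satisfy linear differential equations along rational curves. These equations have algebraic coefficients and involve only holomorphic derivatives.

We study the differential module generated by all holomorphic derivatives of the dual metric. Unless $X$ has a projective factor, this module is constant along enough subvarieties to connect any two points. It therefore has finite rank and algebraic solutions. Smoothness of the metric then shows that these solutions give global vector fields.

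The use of flat directions along rational curves comes from Mok [Mo1]. For Hermitian symmetric spaces of higher rank, metric rigidity of the kind in Theorem B is also due to him [Mo2]. Propagation along chains is inspired by Hwang and Mok's Cartan–Fubini theorem [HM1]. The torsion-twisted connection used below is Ustinovskiy's [U1, U2].

### Standard facts

We use the basic deformation theory of rational curves [Ko, Chapter II] and the following results.

**(F1)** A rationally chain connected projective manifold is rationally connected and simply connected. See [Ko, IV.3] and [Deb, Chapter 4].

**(F2)** Given finitely many proper families of rational curves on a projective manifold, there is a proper morphism, defined on a dense Zariski open subset, whose fibres are equivalence classes for the relation "joined by a chain of members" [Ko, IV.4.16].

**(F3)** If a projective manifold is chain connected by proper families of connected rational $1$-cycles, then the components of these cycles span the space $N_1$ of numerical curve classes [Ko, IV.3.13.3].

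**(F4)** A regular holomorphic foliation on a compact Kähler manifold, with a compact rationally connected leaf, consists of the fibres of a holomorphic submersion onto a compact manifold [Hö, Corollary 2.11].

**(F5)** Let $H$ be a proper irreducible component of the normalized space of rational curves on a projective manifold $X$, whose members cover $X$. For general $x$, let $H_x$ be the normalized space of members through $x$, and let $\mathcal C_x\subset\mathbb P(T_xX)$ be the variety of their tangent directions.

- The space $H_x$ is smooth, and $H_x\to\mathcal C_x$ is the normalization [Ke, HM2].
- At the direction of a general member $f$ with $f(0)=x$, the affine tangent space of $\mathcal C_x$ is $T_f^+$, the fibre at $0$ of the sum of the positive summands of $f^*T_X$. See [Ar, §2].
- If $\mathcal C_x$ is a linear $\mathbb P^d$, then a dense open subset of $X$ is a $\mathbb P^{d+1}$-bundle, and every member of $H$ meeting this subset is a line in a fibre [Ar, Theorem 3.1].

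## 2. Rational curves and smooth fibrations

For a $(1,0)$-form $\xi$, put
$$\xi^\sharp=\xi_i\,g^{i\bar j}\,\partial/\partial\bar z_j .$$
The bundle $\overline{T_X}$ has antiholomorphic transition functions. Thus a vector $v$ of type $(1,0)$ acts on its smooth sections by differentiating coefficients. The formula for the Chern connection on $\Omega_X$ reads
$$(\nabla_v\xi)^\sharp=v(\xi^\sharp). \tag{1}$$
The same holds after pulling back by a holomorphic map.

In the proofs of Theorems A and B, curvature enters only through the following property.

**(P)** *For every holomorphic map $f:\mathbb P^1\to X$, every holomorphic section of $f^*\Omega_X$ is parallel.*

**Lemma 1.** *Condition* (O) *implies* (P). *If* (P) *holds, every rational curve on $X$ is free.*

*Proof.* Let $\xi\in H^0(\mathbb P^1,f^*\Omega_X)$. Then $\xi\circ df$ is a holomorphic $1$-form on $\mathbb P^1$, so it vanishes. In a local coordinate $t$, this says that $w=\overline{\xi^\sharp}$ is orthogonal to $f'$. Therefore
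$$\partial_t\partial_{\bar t}|\xi|^2=|\nabla_t\xi|^2+R(f',\overline{f'},w,\bar w)\ge|\nabla_t\xi|^2 .$$
The subharmonic function $|\xi|^2$ is constant, so $\nabla\xi=0$.

If $f^*T_X$ had a summand of negative degree, $f^*\Omega_X$ would have a nonzero section with a zero. Such a section is not parallel. ∎

**Lemma 2.** *If $X'\times X''$ has a metric satisfying* (P), *or* (G), *then so does $X'$.*

*Proof.* Fix a point of $X''$ and give the subbundle $\Omega_{X'}\subset\Omega_{X'\times X''}|_{X'}$ the induced metric. Its Chern connection is the orthogonal projection of the ambient one, so (P) is inherited. Dually, $T_{X'}$ has the quotient metric, so (G) is inherited. ∎

The *torsion-twisted connection* $\nabla^T$ on $T_X$ has $(0,1)$-part $\bar\partial$. On local holomorphic vector fields it is given by
$$\nabla^T_wv=\nabla_vw+[w,v].$$
For a submersion $\pi$, write $T_\pi=\ker d\pi$. The next lemma is a metric counterpart of the smoothness of contractions in [DPS].

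**Lemma 3.** *Let $X$ be a projective manifold with a metric satisfying* (P). *Let $\pi^\circ:X^\circ\to B^\circ$ be a smooth proper morphism with rationally connected fibres, where $X^\circ\subset X$ is dense and Zariski open. Then its fibres are fibres of a smooth morphism $\pi:X\to B$, with connected fibres, onto a projective manifold. Moreover:*

1. *$\nabla_v(\pi^*\alpha)=0$ for every $v\in T_\pi$ and every local holomorphic $1$-form $\alpha$ on $B$;*
2. *$T_\pi$ is parallel for $\nabla^T$.*

*Proof.* Let $\beta$ be the pullback of a local holomorphic $1$-form on $B^\circ$. By (P), it is parallel along every rational curve in a fibre. At a general point of a fibre, tangent vectors to very free curves span the tangent space of the fibre. By continuity, $\nabla_v\beta=0$ for all vertical $v$.

Let $v,w$ be local holomorphic vector fields, with $v$ vertical. Since $\beta(v)=0$,
$$\beta(\nabla^T_wv)=v(\beta(w))-\beta([v,w])=d\beta(v,w)=0 .$$
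So $T_{\pi^\circ}$ is $\nabla^T$-parallel on $X^\circ$.

Fix $x\in X^\circ$. The complement of $X^\circ$ has real codimension at least two, so every smooth loop at $x$ is a $C^1$-limit of loops at $x$ in $X^\circ$. Hence the holonomy of $\nabla^T$ on $X$ preserves $T_{\pi^\circ,x}$, and $T_{\pi^\circ}$ extends to a parallel subbundle of $T_X$. This subbundle is holomorphic because $(\nabla^T)^{0,1}=\bar\partial$. It is integrable by continuity.

Now (F4) gives $\pi$, and assertion 1 extends by continuity. Let $d$ be the fibre dimension and $\omega$ a Kähler form on $X$ with integral class. The fibre integral $\pi_*\omega^{d+1}$ is a Kähler form with integral class, so $B$ is projective. ∎

**From now until the end of §5, $X$ is a rationally connected projective manifold of dimension $n>0$, and $g$ satisfies (P).**

By (F3), rational curves span $N_1(X)$. Call a rational curve *indecomposable* if its numerical class is not a sum of two or more classes of rational curves. By induction on an ample degree, indecomposable curves span $N_1(X)$. Choose a basis $\gamma_1,\dots,\gamma_r$ represented by such curves.

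Let $H_i$ be a component of the normalized space of rational curves whose members have class $\gamma_i$. Write its universal family as
$$X\xleftarrow{\ e_i\ }U_i\xrightarrow{\ q_i\ }H_i .$$
Indecomposability makes $H_i$ projective. All its members are free, so $H_i$ is smooth, $q_i$ is a smooth $\mathbb P^1$-fibration, and $e_i$ is smooth and surjective. The finite part of the Stein factorization of $e_i$ is étale. Since $X$ is simply connected, $e_i$ has connected fibres.

**Proposition 4.** *Any two points of $X$ are joined by a chain of members of $H_1,\dots,H_r$. For each $i$ there are morphisms $\pi_i:X\to B_i$ and $\varphi_i:X\to Y_i$, as in Lemma 3, such that:*

1. *$\pi_i$ contracts all members of $H_i$, and its general fibre is an $H_i$-chain equivalence class;*
2. *$Y_i$ has positive dimension and Picard number one;*
3. *$(\pi_i,\varphi_i):X\to B_i\times Y_i$ is an immersion.*

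*Proof.* For $I\subset\{1,\dots,r\}$, apply (F2) to the families $H_i$ with $i\in I$. Generic smoothness, (F1) and Lemma 3 give a smooth morphism $\pi_I$ whose general fibres are the chain equivalence classes. For $I=\varnothing$ it is the identity.

The map $\pi_I$ contracts the general member of each of these families. By numerical equivalence it contracts every member. By (F3), every curve in a general fibre has class in the span of $\{\gamma_i:i\in I\}$.

For $I=\{1,\dots,r\}$, the map $\pi_I$ contracts a basis of $N_1(X)$, so it is constant. This proves the first assertion.

Put $\pi_i=\pi_{\{i\}}$ and $\varphi_i=\pi_{\{j:j\ne i\}}$. The target $Y_i$ is not a point, since $r-1$ classes cannot span $N_1(X)$. Pullback embeds $N^1(Y_i)$ in the one-dimensional annihilator of $\{\gamma_j:j\ne i\}$. So $Y_i$ has Picard number one, and the pullback of an ample divisor on $Y_i$ is positive on $\gamma_i$.

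It follows that $\varphi_i$ is finite on a general fibre of $\pi_i$. Thus $T_{\pi_i}\cap T_{\varphi_i}=0$ at some point. Both subbundles are $\nabla^T$-parallel, so their intersection is zero everywhere. ∎

## 3. The differential module of the metric

All fields below are function fields of irreducible complex varieties. A *connection over $K$* is a $K$-vector space, possibly of infinite dimension, with an integrable connection. In particular, the Lie algebra $\operatorname{Der}(K)$ of $\mathbb C$-derivations acts on it.

If $K\subset L$ and $\mathcal N$ is a connection over $K$, then $\mathcal N_L=L\otimes_K\mathcal N$ has the pullback connection. For a transcendence basis $(z_j)$ of $K$, it is given by
$$\delta(c\otimes m)=\delta(c)\otimes m+\sum_jc\,\delta(z_j)\otimes\partial_{z_j}m .$$

If $k\subset L$ and $\mathcal N$ is a connection over $L$, let $\mathcal N^{[k]}$ be the $L$-span of the elements killed by $\operatorname{Der}_k(L)$.

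**Lemma 5.** *Suppose that $k$ is algebraically closed in $L$.*

1. *Let $E$ be a finite-dimensional $k$-vector space. Every $L$-subspace of $L\otimes_kE$ stable under $\operatorname{Der}_k(L)$ equals $L\otimes_kE'$ for some subspace $E'\subset E$.*
2. *The space $\mathcal N^{[k]}$ is a subconnection of $\mathcal N$, and it is the pullback of a connection over $k$.*

*Proof.* The constants of $\operatorname{Der}_k(L)$ are exactly $k$.

For 1, fix a basis of $E$ and take the reduced row echelon basis of the subspace. A derivative of one of its vectors lies in the subspace and has zero pivot entries, so it vanishes. Thus the basis has entries in $k$.

For 2, let $\mathcal N_0$ be the $k$-space of elements killed by $\operatorname{Der}_k(L)$. Extend $\partial\in\operatorname{Der}(k)$ to $\tilde\partial\in\operatorname{Der}(L)$. For $\delta\in\operatorname{Der}_k(L)$, we have $[\delta,\tilde\partial]\in\operatorname{Der}_k(L)$. So $\tilde\partial$ preserves $\mathcal N_0$, and its action there is independent of the extension.

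This makes $\mathcal N_0$ a connection over $k$. The natural map $L\otimes_k\mathcal N_0\to\mathcal N$ is a map of connections with image $\mathcal N^{[k]}$. Its kernel is zero by assertion 1, applied to finite-dimensional subspaces of $\mathcal N_0$. ∎

The hypothesis of Lemma 5 holds for the field extension of any smooth proper morphism with connected fibres.

Put $K=\mathbb C(X)$, and let $\Omega_K$ be the space of rational $1$-forms. For a dominant morphism $e:W\to X$, let $\mathcal S_W$ be the space of smooth sections of $e^*\overline{T_X}$ defined on some smooth dense Zariski open subset of $W$. Two sections are identified if they agree on a smaller such subset. Rational vector fields act by holomorphic differentiation of coefficients, so $\mathcal S_W$ is a connection over $\mathbb C(W)$.

Identify $\Omega_K$ with a $K$-subspace of $\mathcal S_X$ by $\xi\mapsto\xi^\sharp$.

**Definition.** Let $\mathcal M\subset\mathcal S_X$ be the smallest subconnection containing $\Omega_K$.

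Concretely, $\mathcal M$ is spanned over $K$ by the rows of $(g^{i\bar j})$ and all their holomorphic derivatives.

**Lemma 6.** *Let $e:W\to X$ be smooth and proper with connected fibres, and put $L=\mathbb C(W)$. The natural map of connections $\mathcal M_L\to\mathcal S_W$ is injective.*

*Proof.* Write an element of the kernel as $\sum c_j\otimes m_j$, with the $c_j\in L$ linearly independent over $K$. The generic fibre of $e$ is geometrically integral. Hence the restrictions of the $c_j$ to a general fibre are linearly independent over $\mathbb C$. On a dense open subset of the fibre over a general point $x$, we have $\sum c_j(w)m_j(x)=0$. Thus all $m_j(x)$ vanish for general $x$, and $m_j=0$. ∎

Call a diagram of projective manifolds
$$X\xleftarrow{\ e\ }W\xrightarrow{\ q\ }Q$$
a *trivializing family* if both maps are smooth and surjective with connected fibres, and
$$\mathcal M_{\mathbb C(W)}=(\mathcal M_{\mathbb C(W)})^{[\mathbb C(Q)]}.$$
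By Lemma 5, the pullback of $\mathcal M$ to $W$ is then the pullback of a connection over $\mathbb C(Q)$.

**Proposition 7.** *Suppose that $X$ has no projective factor. For each $i$, at least one of*
$$X\xleftarrow{\ \mathrm{id}\ }X\xrightarrow{\ \pi_i\ }B_i,
\qquad
X\xleftarrow{\ e_i\ }U_i\xrightarrow{\ q_i\ }H_i$$
*is a trivializing family.*

*Proof.* Drop the index $i$. By Proposition 4, $\dim B+\dim Y\ge n$.

**Case 1: $\dim B+\dim Y>n$.** We show that the first family is trivializing. Put $\mathcal M'=\mathcal M^{[\mathbb C(B)]}$. It is a subconnection, so it suffices to prove $\Omega_K\subset\mathcal M'$.

By Lemma 3 and (1), $\mathcal M'$ contains all rational sections of $\pi^*\Omega_B$.

Let $k=\mathbb C(Y)$. For the same reason, $\operatorname{Der}_k(K)$ kills $\Omega_k\subset\Omega_K\subset\mathcal M$. Lemma 5 gives
$$\mathcal M'\cap(K\otimes_k\Omega_k)=K\otimes_kE$$
for some $E\subset\Omega_k$. We claim that $E=\Omega_k$.

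Otherwise a nonzero rational vector field $u$ on $Y$ annihilates $E$. The space $K\otimes_kE$ contains the rational sections of $\pi^*\Omega_B\cap\varphi^*\Omega_Y$. This bundle is the annihilator of the subbundle $d\varphi(T_\pi)\subset\varphi^*T_Y$. Therefore, wherever $u$ is regular,
$$u(y)\in d\varphi(T_{\pi,x})\quad\text{for all }x\in\varphi^{-1}(y). \tag{2}$$

Let $m=n-\dim Y$, and let $\omega$ be a Kähler form on $B$ with integral class. The fibre integral
$$\eta=\varphi_*(\pi^*\omega^{m+1})$$
is a closed semipositive $(1,1)$-form on $Y$ with integral class.

For $0\ne v\in T_yY$, the number $-\sqrt{-1}\,\eta(v,\bar v)$ is the integral of a nonnegative density on $\varphi^{-1}(y)$. This density is positive at $x$ exactly when $d\pi$ is injective on the $(m+1)$-dimensional space $(d\varphi_x)^{-1}(\mathbb Cv)$. Since $d\pi$ is injective on $T_\varphi$, this happens exactly when $v\notin d\varphi(T_{\pi,x})$.

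The rank of $T_\pi$ is $n-\dim B<\dim Y$, so $\eta\ne0$. As $Y$ has Picard number one, $[\eta]$ is ample. On the other hand, (2) shows that $\eta$ is degenerate on a dense open set. Hence $\int_Y\eta^{\dim Y}=0$, a contradiction.

Thus $\mathcal M'$ also contains the rational sections of $\varphi^*\Omega_Y$. Since $(\pi,\varphi)$ is an immersion, $\pi^*\Omega_B+\varphi^*\Omega_Y=\Omega_X$. Hence $\mathcal M'=\mathcal M$.

**Case 2: $\dim B+\dim Y=n$.** Now $(\pi,\varphi)$ is a finite étale cover. Its target is rationally connected, hence simply connected, so $X\cong B\times Y$.

We show that the second family is trivializing. Put $L=\mathbb C(U)$ and $\mathcal M'=(\mathcal M_L)^{[\mathbb C(H)]}$. This is a subconnection, so it is stable under $\operatorname{Der}_K(L)$. By Lemma 5,
$$\mathcal M'\cap(L\otimes_K\Omega_K)=L\otimes_KE$$
for some $E\subset\Omega_K$. The connection $\mathcal M_L$ is generated by $\Omega_K$, so it suffices to prove $E=\Omega_K$.

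A rational section $\xi$ of $q_*e^*\Omega_X$ defines an element of $L\otimes_K\Omega_K$. By (P) and (1), its image in $\mathcal S_U$ is killed by holomorphic differentiation along the fibres of $q$. By Lemma 6, the same holds in $\mathcal M_L$. Hence $\xi\in L\otimes_KE$. By generic base change, such sections span $H^0(\mathbb P^1,f^*\Omega_X)$ for a general member $f$ of $H$.

Suppose that a nonzero rational vector field $u$ on $X$ annihilates $E$. Take a general point $x$ and a general member $f$ with $f(0)=x$. Then $u(x)$ is annihilated by the values at $0$ of all sections of $f^*\Omega_X$. Since $f$ is free, this means
$$0\ne u(x)\in T_f^+ . \tag{3}$$

We now use an argument of Araujo [Ar, §4]. The variety $\mathcal C_x$ is irreducible, because $e^{-1}(x)$ is smooth and connected. By (3) and (F5), its affine cone $\widehat{\mathcal C}_x$ is invariant under translation by $\mathbb Cu(x)$.

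By (F5), the normalization of this cone is smooth away from the vertex. Translating by $u(x)$ shows that it is smooth at the vertex too. Its coordinate ring is positively graded and regular, so it is a weighted polynomial ring. Scaling acts freely away from the vertex, so all weights are one. The normalization map to $T_xX$ is equivariant, and therefore linear. Thus $\mathcal C_x$ is a linear space $\mathbb P^d$.

By (F5), a dense open subset of $X$ is a $\mathbb P^{d+1}$-bundle. The members of $H$ through a general point are all the lines through that point in its fibre. So the general $H$-chain equivalence class is $\mathbb P^{d+1}$. This class is a fibre of $\pi$, whence $Y\cong\mathbb P^{d+1}$. This contradicts the assumption that $X$ has no projective factor. ∎

## 4. Finite rank and algebraic solutions

**Proposition 8.** *Suppose that $X$ has no projective factor. Then $\dim_K\mathcal M<\infty$. Moreover, for some finite extension $K'/K$, the connection $\mathcal M_{K'}$ has a basis of horizontal elements.*

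*Proof.* For each $i$, choose a trivializing family $X\leftarrow W_i\to Q_i$ from Proposition 7. Put $C_i=W_i\times_{Q_i}W_i$, with its two maps $s_i,t_i:C_i\to X$. These maps are smooth and proper with connected fibres. The image of $(s_i,t_i)$ contains every pair of points lying on a member of $H_i$.

Over $\mathbb C(C_i)$ we have an isomorphism of connections
$$s_i^*\mathcal M\cong t_i^*\mathcal M,$$
because both are pullbacks of the same connection over $\mathbb C(Q_i)$.

For a finite sequence $i_1,\dots,i_l$, form the space of chains
$$Z=C_{i_1}\times_X\cdots\times_XC_{i_l},$$
with endpoint maps $s,t:Z\to X$. It is a connected projective manifold and dominates each factor. Composing the isomorphisms above gives
$$s^*\mathcal M\cong t^*\mathcal M\quad\text{over }L=\mathbb C(Z). \tag{4}$$

By Proposition 4, the countably many closed subvarieties $(s,t)(Z)$ cover $X\times X$. So one of them equals $X\times X$. Fix such a $Z$, and identify the two sides of (4).

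The space $t^*\Omega_K$ has finite dimension. It is therefore contained in $s^*E=L\otimes_{K,s}E$ for some finite-dimensional $K$-subspace $E\subset\mathcal M$. The space $s^*E$ is stable under $\operatorname{Der}_{s^*K}(L)$.

Let $\partial\in\operatorname{Der}(K)$. The derivation $(0,\partial)$ of $\mathbb C(X\times X)$ extends to a derivation $\delta$ of $L$. It kills $s^*K$ and satisfies
$$\delta(t^*m)=t^*(\partial m)\qquad(m\in\mathcal M).$$
Consequently $\{m\in\mathcal M:t^*m\in s^*E\}$ is a subconnection containing $\Omega_K$. It equals $\mathcal M$, so $\dim_K\mathcal M\le\dim_KE<\infty$.

Choose a $K$-basis of $\mathcal M$, with connection matrix $A$. Its pullback by $s$ is horizontal along the fibres of $s$. Expressing this basis in terms of its pullback by $t$ gives a matrix $\Phi\in GL_{\dim\mathcal M}(L)$ such that
$$d\Phi+(t^*A)\Phi=0\quad\text{along the fibres of }s.$$

A general fibre of $s$ dominates $X$ under $t$. Inside it, choose an irreducible $n$-dimensional subvariety that dominates $X$ and on which $\Phi$ is generically defined and invertible. A component of a general complete intersection will do. Its function field $K'$ is finite over $K$, and the restriction of $\Phi$ gives a horizontal basis of $\mathcal M_{K'}$. ∎

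## 5. From algebraic solutions to global vector fields

Let
$$h=g^{i\bar j}\,\frac{\partial}{\partial z_i}\otimes\frac{\partial}{\partial\bar z_j}$$
be the dual metric.

We use polarization in the following form. Let $V_a,W_a$ be finitely many holomorphic sections of a vector bundle on a connected manifold. Then
$$\sum_aV_a\otimes\overline{W_a}=0,\quad W_a\text{ linearly independent over }\mathbb C
\quad\Longrightarrow\quad V_a=0\text{ for all }a. \tag{5}$$
Indeed, Taylor expansion gives $\sum V_a(z)\otimes\overline{W_a(z')}=0$ for independent nearby points $z,z'$.

Say that a Hermitian tensor has *finite type* on a connected open set if it is a finite sum $\sum V_a\otimes\overline{W_a}$ there, with $V_a,W_a$ holomorphic. By (5), such a tensor determines a unique element of the algebraic tensor product of the space of holomorphic sections with its conjugate. This element is Hermitian. By linear algebra, it has a *reduced expression*
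$$\sum_{\alpha,\beta}a_{\alpha\beta}V_\alpha\otimes\overline{V_\beta},$$
where the $V_\alpha$ are linearly independent and $(a_{\alpha\beta})$ is Hermitian and invertible. The span of the $V_\alpha$ is uniquely determined and lies in the span of the original $V_a$. It is compatible with restriction to smaller connected open sets.

**Proposition 9.** *Suppose that $X$ has no projective factor. Then $h$ has finite type on all of $X$.*

*Proof.* **Step 1: a finite cover.** Let $p:X'\to X$ be the normalization of $X$ in the field $K'$ of Proposition 8. Let $(m_a)$ be a horizontal basis of $\mathcal M_{K'}$. For $\xi\in\Omega_K$, write
$$1\otimes\xi^\sharp=\sum_aV_a(\xi)\,m_a .$$
The $K$-linear maps $V_a:\Omega_K\to K'$ are rational sections of $p^*T_X$.

The image of $m_a$ in $\mathcal S_{X'}$ is killed by all holomorphic derivatives. It therefore equals $\overline{W_a}$, where $W_a$ is a holomorphic section of $p^*T_X$ on a dense Zariski open set. Thus $p^*h=\sum V_a\otimes\overline{W_a}$ on such a set, which is connected. Passing to a reduced expression gives
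$$p^*h=\sum_{\alpha,\beta}a_{\alpha\beta}V_\alpha\otimes\overline{V_\beta}, \tag{6}$$
where the $V_\alpha$ are rational sections of $p^*T_X$.

In particular, $h$ has finite type near every point of some dense Zariski open set $X^\circ\subset X$.

**Step 2: removal of poles and branching.** Let $D$ be a divisorial component of $X\setminus X^\circ$, and let $D'\subset X'$ be a prime divisor above it. Near a general point of $D'$, there are local coordinates $(w,z)\in\mathbb C\times\mathbb C^{n-1}$ in which
$$p(w,z)=(w^m,z),$$
and the $V_\alpha$ have poles only along $w=0$. In the coordinate frame of $T_X$, expand
$$V_\alpha=\sum_{j\ge-b}V_{\alpha,j}(z)\,w^j ,$$
with a common bound $b\ge0$ on the pole orders.

Multiply (6) by $|w|^{2b}$. By continuity, we obtain an identity of smooth functions near the origin:
$$|w|^{2b}h(w^m,z)=\sum_{\alpha,\beta}a_{\alpha\beta}\,(w^bV_\alpha)\otimes\overline{(w^bV_\beta)}.$$
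Compare Taylor series in $w,\bar w,z,\bar z$. Since $h$ is smooth, the variable $w$ occurs on the left only with exponents in $b+m\mathbb Z_{\ge0}$. The right side is real analytic. Hence, for $j\notin m\mathbb Z_{\ge0}$,
$$\sum_\beta\Big(\sum_\alpha a_{\alpha\beta}V_{\alpha,j}\Big)\otimes\overline{(w^bV_\beta)}=0 .$$
By (5) and the invertibility of $(a_{\alpha\beta})$, all these coefficients $V_{\alpha,j}$ vanish.

So every $V_\alpha$ is a holomorphic function of $(w^m,z)$, and it descends locally to a holomorphic vector field on $X$. It follows that $h$ has finite type near every point outside an algebraic subset $\Sigma\subset X$ of codimension at least two.

**Step 3: globalization.** On $X\setminus\Sigma$, the spans occurring in the local reduced expressions of $h$ form a locally constant sheaf of finite-dimensional spaces of holomorphic vector fields. Since $X$ is simply connected, so is $X\setminus\Sigma$. The sheaf therefore has a global basis $V_1,\dots,V_N$.

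By (5), the coefficients of $h$ in this basis are locally constant, hence constant. By Hartogs' theorem, the $V_\alpha$ extend to $X$. The identity $h=\sum a_{\alpha\beta}V_\alpha\otimes\overline{V_\beta}$ extends by continuity. ∎

## 6. Proofs of the main results

**Proof of Theorem B.** Combine Lemma 1 and Proposition 9. ∎

**Proof of Theorem A.** If $X$ is rational homogeneous, then $T_X$ is a quotient of a trivial bundle. The quotient of a constant metric satisfies (G), and (G) implies (O).

By Lemma 1, it remains to show that a rationally connected projective manifold with a metric satisfying (P) is rational homogeneous. We use induction on the dimension, starting with a point.

If $X\cong X'\times\mathbb P^a$ with $a\ge1$, apply Lemma 2 and the induction hypothesis to $X'$.

Otherwise, Proposition 9 gives $h=\sum a_{\alpha\beta}V_\alpha\otimes\overline{V_\beta}$ with global holomorphic vector fields $V_\alpha$. A covector at $x$ that annihilates all $V_\alpha(x)$ has length zero, so it is zero. Hence the $V_\alpha$ span $T_X$ at every point, and $\operatorname{Aut}^0(X)$ acts transitively.

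By the Borel–Remmert theorem [BR], $X$ is the product of a torus and a rational homogeneous manifold. The torus is trivial because $X$ is simply connected. ∎

For the corollaries, note that under (G) the Chern–Ricci form $\rho$ is semipositive, and
$$\rho(v,\bar v)=0\quad\Longrightarrow\quad R(v,\cdot,\cdot,\cdot)=0. \tag{7}$$
Indeed, if $\rho(v,\bar v)=0$, then the semipositive form $R(v,\bar v,\cdot,\cdot)$ has trace zero and so vanishes. For each $w$, the vector $v$ is then in the kernel of the semipositive form $R(\cdot,\cdot,w,\bar w)$. Polarizing in $w$ gives (7).

**Proof of Corollary C.** If $\rho$ is degenerate at every point, then (7) shows that all top-degree products of Chern forms vanish. Under either hypothesis, $\rho$ is therefore positive somewhere.

A semipositive line bundle that is positive at one point is big, by the Siu–Demailly solution of the Grauert–Riemenschneider conjecture [Dem]. Thus $-K_X$ is big and $X$ is Moishezon. Condition (G) makes $T_X$ nef, and a Moishezon manifold with nef tangent bundle is projective [DPS, §4].

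A projective manifold with nef and big anticanonical bundle is rationally connected [Zh]. Theorem A now applies. ∎

**Proof of Corollary D.** Suppose that $X$ has a metric satisfying (G). Then $-K_X$ is Hermitian semipositive. By the structure theorem of Campana–Demailly–Peternell [CDP], $X$ has a Kähler metric whose universal cover splits holomorphically and isometrically as
$$\mathbb C^q\times S\times F .$$
Here $\mathbb C^q$ is flat, $S$ is compact and simply connected with trivial canonical bundle, and $F$ is projective and rationally connected.

By Lemma 2, both $S$ and $F$ carry Hermitian metrics satisfying (G). By Theorem A, $F$ is rational homogeneous.

On the compact Kähler manifold $S$, the Chern–Ricci form of this Hermitian metric is semipositive and exact, hence zero. By (7), its Chern connection is flat. As $S$ is simply connected, $\Omega_S$ is trivialized by parallel forms, which are holomorphic. Since $b_1(S)=0$, the manifold $S$ is a point.

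The deck transformations are holomorphic isometries of the Kähler product $\mathbb C^q\times F$. They preserve the foliation by the compact fibres $F$, and hence also its orthogonal complement. So they lie in $(\mathbb C^q\rtimes U(q))\times G_c$, where $G_c$ is the compact group of holomorphic isometries of $F$.

Conversely, given such a quotient, choose a $G_c$-invariant inner product on $H^0(F,T_F)$. The quotient metric on $T_F$ is $G_c$-invariant and satisfies (G). Its product with the flat metric on $\mathbb C^q$ descends to $(\mathbb C^q\times F)/\Gamma$. ∎
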